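\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}
\allowdisplaybreaks

\begin{document}

\title[Gibbs measure evolution for quintic radial NLW]{Gibbs measure evolution for the radial quintic wave equation on the 3d ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bourgain and Bulut proved that the Galerkin approximations of the radial wave equation $u_{tt}-\Delta u+|u|^\alpha u=0$ on the unit ball of $\R^3$ converge almost surely when $\alpha<4$. We treat the critical power $\alpha=4$. The Gibbs measure exists at every temperature and is singular with respect to the free measure. At low temperature we prove, almost surely for each of these two measures, global existence, uniqueness in a deterministic class, and convergence of the Galerkin approximations for all times. The resulting flow preserves the Gibbs measure. For $\alpha>6$, convergence with free data is false.
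\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the radial defocusing wave equation on the unit ball of $\R^3$, with the energy-critical nonlinearity $u^5$ and random data lying below $H^{1/2}$. This is the first power left open by Bourgain and Bulut \cite{BB}, and the first for which the Gibbs measure has no density with respect to the free measure. We begin by constructing the Gibbs measure at any temperature. We then show that at low temperature the convergence theorem of \cite{BB} extends to this power, and that the limit is a uniquely determined, measure preserving flow.

\subsection{The initial value problem}

Let $B\subset\R^3$ be the unit ball, and consider radial real solutions of
\begin{equation*}
(NLW)\qquad u_{tt}-\Delta u+|u|^\alpha u=0,\qquad u|_{\partial B}=0,\qquad (u,u_t)|_{t=0}=(u_0,u_1).
\end{equation*}
Let $e_n(x)=\sqrt2\sin(n\pi|x|)/|x|$, and let $P_N$ be the orthogonal projection onto the span of $e_1,\dots,e_N$. The truncated problem
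\begin{equation}\label{trunc}
\partial_t^2u_N-\Delta u_N+P_N(|u_N|^\alpha u_N)=0,\qquad (u_N,\partial_tu_N)|_{t=0}=(P_Nu_0,P_Nu_1)
\end{equation}
has global solutions, by conservation of energy. The \emph{free measure} $\mu_F$ at temperature $\theta>0$ is the law of
\[
(u_0,u_1)=\sqrt\theta\,\Big(\sum_n\frac{g_n}{n\pi}e_n,\ \sum_n g_n'e_n\Big),
\]
where $g_n,g_n'$ are independent standard real Gaussians.

From now on $\alpha=4$, except in Proposition \ref{prop-fail}. With $r=|x|$ and $v=ru$, the equation reads
\[
v_{tt}-v_{rr}+F=0,\qquad F=r^{-4}v^5.
\]
Let $X$ be the space of continuous mean zero functions on $\mathbb T=\R/2\mathbb Z$, with the supremum norm. We describe a state by its \emph{profile} $f\in X$, defined by
\[
v(r)=f(r)-f(-r),\qquad v_t(r)=f'(r)-f'(-r).
\]
Then $\|(u,u_t)\|_{H^s\times H^{s-1}}\sim\|f\|_{H^s(\mathbb T)}$, and $P_N$ becomes the usual Fourier projection. The initial profile is called $\phi$, and $(v_0,v_1)=(ru_0,ru_1)$. Under $\mu_F$, $\phi'$ is a white noise of variance $\theta/2$ with its mean removed. The Duhamel formula becomes
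\begin{equation}\label{duh}
f(t,x)=\phi(x+t)+\int_0^tG(\tau,x+t-\tau)\,d\tau,
\end{equation}
where $G(t,x)=\frac12\int_{|x|}^1F\,dr-\frac12\int_0^1rF\,dr$ for $|x|\le1$. The profile $f_N$ of $u_N$ obeys the same formula with $P_N\phi$ and $P_NG$.

A \emph{solution} on an interval $I$ is a function $f\in C(I;X)$ which satisfies \eqref{duh} and, on each compact subinterval, a bound
\begin{equation}\label{class}
|v(t,r)|\le Ar^{9/20}.
\end{equation}
This bound gives $|G|\lesssim A^5|x|^{-3/4}$, so the integral in \eqref{duh} converges.

Finally, the truncated Gibbs measures are
\[
d\mu_N=Z_N^{-1}e^{-V(P_N\phi)}d\mu_F,\qquad V(\phi)=\frac1{6\theta}\int_0^1r^{-4}v_0^6\,dr,
\]
where $Z_N\le 1$ is the normalizing constant. By Liouville's theorem, \eqref{trunc} preserves the law of $P_N\phi$ under $\mu_N$.

\subsection{Discussion of the main results}

Following the invariant measure method of \cite{Bo}, Burq and Tzvetkov \cite{BT1} obtained global solutions of (NLW) for $\alpha<3$. For $\alpha=2$, de Suzzoni \cite{dS} proved invariance of the Gibbs measure, and Xu \cite{Xu} recast the problem in H\"older spaces and passed to infinite volume. Bourgain and Bulut \cite{BB} proved that $(u_N)$ converges almost surely in $C_tH^s_x$, $s<1/2$, for every $\alpha<4$. To our knowledge this is the largest range treated so far. See \cite{BCST} for recent progress on the Schr\"odinger equation on the ball, and \cite{BDNY} for an invariant singular Gibbs measure for the cubic wave equation on $\mathbb T^3$.

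Two difficulties appear at $\alpha=4$. First, $V=\infty$ almost surely under $\mu_F$. Second, the equation and the local law of the data are invariant under the same scaling, so nothing is gained by shortening the time interval.

\vspace{0.1in}
\noindent{\bf 1.2.1. The Gibbs measure.} The first difficulty can be overcome at all temperatures.

\begin{theorem}\label{thm1}
Let $\alpha=4$ and $\theta>0$. The measures $\mu_N$ converge weakly on $X$ to a probability measure $\mu_G$, which is singular with respect to $\mu_F$. There is a probability measure $\PP$ on $C(\R;X)$, carried by solutions and invariant under time translations, under which $f(0)$ has law $\mu_G$.
\end{theorem}

The measure is identified by the Feynman--Kac formula, as in \cite{MV,Xu}, and $\PP$ is obtained by compactness, as in \cite{BTT}.

\vspace{0.1in}
\noindent{\bf 1.2.2. Uniqueness and convergence.} Our main result is the following.

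\begin{theorem}\label{thm2}
There is $\theta_0>0$ such that the following holds for $\alpha=4$ and $0<\theta\le\theta_0$. For $\mu_F$-almost every $\phi$, and also for $\mu_G$-almost every $\phi$:
\begin{enumerate}
\item[(i)] There is a global solution $f(t)=\Phi_t\phi$. Every solution with datum $\phi$, on any interval containing $0$, coincides with it.
\item[(ii)] For all $s<\frac12$ and $T<\infty$, the full sequence $(u_N,\partial_tu_N)$ converges to $(u,u_t)$ in $C([-T,T];H^s\times H^{s-1})$.
\end{enumerate}
For all $t,t'\in\R$, the map $\Phi_t$ preserves $\mu_G$, and $\Phi_{t+t'}=\Phi_t\Phi_{t'}$ holds $\mu_G$-almost surely. Moreover, the time average $\int_0^{1/2}(\Phi_t)_*\mu_F\,dt$ is absolutely continuous with respect to $\mu_G$.
\end{theorem}

The difference of two solutions solves a linear equation with a potential of size $r^{-2}(r^{-1/2}v)^4$. The factor $r^{-1/2}v$ is usually small, but it is unbounded, and we must exclude long causal chains of regions where it is large. The proof has three ingredients.

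The first is a Morawetz estimate above every slowly varying curve, with a right side linear in the hyperbolic length of the curve. It rests on the flux identity for the inward energy, which Shen \cite{Sh} developed for finite energy solutions. As in \cite{BT2,Br}, we estimate the solution minus a rough wave. Here that wave is the difference between the datum and a taut string (compare \cite{LS}), whose tolerance is chosen according to the solution. The second ingredient turns this estimate into bounds for the linear equation and its adjoint. The third is a second moment argument, in the manner of multiplicative chaos \cite{Ka}, which shows that free data lie on trajectories typical for $\mu_G$.

We do not remove the restriction $\theta\le\theta_0$, and we do not claim that the particular variance used in \cite{BB} satisfies it. Uniqueness at large $\theta$ remains open. As for larger powers, Proposition \ref{prop-fail} shows that (ii) fails for free data when $\alpha>6$, at every temperature. We do not settle the range $4<\alpha\le6$ for free data, nor the range $\alpha>4$ for Gibbs data.

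\section{Preliminary remarks and deterministic estimates}

In this section $C$ and $c$ are absolute constants unless stated otherwise.

\subsection{Characteristic coordinates}

Fix $0<T_0\le1$. A \emph{$\kappa$-solution} with datum $\phi$ is a function $f\in C([0,T_0];X)$, obeying \eqref{class} for some $A$, for which the two sides of \eqref{duh} differ by at most $\kappa$. Let $\tilde v$ be the wave whose profile is the right side of \eqref{duh}. Thus $|v-\tilde v|\le2\kappa$.

Put $b=t+r$ and $a=t-r$. We use coordinates $P=(b,r)$ in the triangle $\Delta=\{0<r<b<T_0\}$. There \eqref{duh} gives
\begin{equation}\label{dal}
\tilde v(P)=\phi(b)-\phi(a)-\frac12\iint_{D(P)}F\,db'dr',
\end{equation}
where $D(P)=\{P'\in\Delta: a'\le a\le b'\le b\}$. For fixed $r'$, the section of $D(P)$ lies in $[a,a+2\min(r,r')]$. If $\partial_+=2\partial_b+\partial_r$ denotes differentiation along the outgoing rays $a=\text{const}$, then
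\begin{equation}\label{ray}
\partial_+\big(\tilde v-\phi(b)\big)=-\int_r^bF(b,r')\,dr'.
\end{equation}

Let $k_P(x)=(r+|x-b|)^{-1}$. Differentiating in $P$ and integrating in $x$, we see that for any Lipschitz path $\Gamma$ starting at $P$,
\begin{equation}\label{geo}
\int_0^1k_P\,dx\le2\log\Big(1+\frac1r\Big),\qquad \int_0^1\sup_{P'\in\Gamma}|k_{P'}-k_P|\,dx\le2\int_\Gamma\frac{|db|+|dr|}r.
\end{equation}

\subsection{Admissible data}

For a closed dyadic interval $J\subset[0,1]$, let $\phi_J$ be the affine function agreeing with $\phi$ at the endpoints of $J$, and set
\[
\beta_J=|J|^{-1/2}\sup_J|\phi-\phi_J|.
\]
A \emph{tree} is a finite family of such intervals which contains all ancestors of its members. Given $\eta>0$, let $K(\phi)$ be the least $K\in[1,\infty]$ such that $|\phi(1)-\phi(0)|^2\le K$ and
\begin{align}
\sum_{J\in\cT}\beta_J^2&\le\eta|\cT|+K&&\text{for every tree }\cT,\label{H1}\\
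\int_{r_0}^1r^{-4}v_0^6\,dr&\le\eta\log(1/r_0)+K&&\text{for every }0<r_0<1.\label{H2}
\end{align}
We call $\phi$ \emph{admissible} if $K(\phi)<\infty$.

\begin{lemma}\label{lem-string}
Let $\eta\le\delta^2/2$ and $K=K(\phi)<\infty$. Let $\sigma$ be positive and continuous on $I=[b_0,b_1]\subset[0,1]$. There is a continuous piecewise affine $h$ such that $|\phi-h|\le\delta\sqrt\sigma$ on $I$ and, for every Lipschitz function $0<\tilde\sigma\le\sigma$,
\[
\int_0^1|h'|^2\le C\eta\Big(\log\big(1+\tilde\sigma(b_0)^{-1}\big)+\int_I\frac{1+|\tilde\sigma'|}{\tilde\sigma}\Big)+CK.
\]
\end{lemma}

\begin{proof}
Starting from $[0,1]$, bisect $J$ whenever $|J|\beta_J^2>\delta^2\inf_{J\cap I}\sigma$. By uniform continuity, the bisected intervals form a finite tree $\cT$. Let $h$ interpolate $\phi$ on the final partition. Then $|\phi-h|\le\delta\sqrt\sigma$ on $I$. Expanding $h'$ in the Haar basis gives $\int|h'|^2\le K+4\sum_\cT\beta_J^2$.

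Let $n$ be the number of dyadic $J$ with $|J|>\inf_{J\cap I}\sigma$. Every other member of $\cT$ has $\beta_J>\delta$, so \eqref{H1} gives $|\cT|\le n+\delta^{-2}(\eta|\cT|+K)$. Hence $|\cT|\le 2n+2\delta^{-2}K$ and $\sum_\cT\beta_J^2\le2\eta n+2K$.

Put $k^*=\sup_{b\in I}k_{(b,\tilde\sigma(b))}$. On each interval counted by $n$ we have $k^*\ge(2|J|)^{-1}$. Summing a geometric series gives $n\le4\int_0^1k^*$, and \eqref{geo} finishes the proof.
\end{proof}

\subsection{A Morawetz estimate for rough data}

Let $\mathcal R_\epsilon$ be the set of $\frac1{100}$-Lipschitz functions $\rho:[0,1]\to[\epsilon/100,1]$. Define
\[
\Omega_\rho=\{P\in\Delta:r>\rho(b)\},\qquad L(\rho)=\int_0^1\frac{db}{\rho},\qquad M(\rho)=\iint_{\Omega_\rho}r^{-5}v^6\,db\,dr.
\]

\begin{proposition}\label{prop-mor}
For every $\omega>0$ there are $\eta,\epsilon_0>0$ with the following property. Let $\epsilon\le\epsilon_0$, and let $f$ be an $\epsilon^3$-solution with admissible datum $\phi$, such that $|v|\le\epsilon^{-1/100}r^{9/20}$. Then
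\[
M(\rho)\le\omega L(\rho)+CK(\phi)\qquad\text{for all }\rho\in\mathcal R_\epsilon.
\]
\end{proposition}

\begin{proof}
Let $\delta>0$ be small, $\eta=\delta^2/2$ and $K=K(\phi)$. For $\rho\in\mathcal R_{\epsilon^3}$, let $b_0$ be the unique point with $\rho(b_0)=b_0$. On $I=[b_0,T_0]$ put
\[
m=\int_\rho^br^{-5}v^6\,dr,\qquad\bar m=m+\frac1\rho,\qquad e=\rho^{-4}v(b,\rho)^6,\qquad e_0=b^{-4}v_0(b)^6,
\]
and let $S(\rho)=\int_Ie$. The bound on $v$ gives
\begin{equation}\label{crude}
\bar m\le C\epsilon^{-3.96}.
\end{equation}
We shall prove that
\begin{equation}\label{main}
2M(\rho)\le S(\rho)+C\delta L(\rho)+CK\qquad(\rho\in\mathcal R_{\epsilon^3}).
\end{equation}
This suffices. Indeed, for $\rho\in\mathcal R_\epsilon$ we have $\lambda\frac d{d\lambda}M(\lambda\rho)=-S(\lambda\rho)$. So \eqref{main} yields
\[
\frac d{d\lambda}\big(\lambda^2M(\lambda\rho)\big)\le C\delta L(\rho)+CK\qquad(\epsilon^2\le\lambda\le1),
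\]
while $\epsilon^4M(\epsilon^2\rho)\le C$ by \eqref{crude}. It remains to integrate in $\lambda$.

To prove \eqref{main} we may assume $b_0<T_0$. Since $\rho(b)\le b$ for $b\ge b_0$, we have $L=L(\rho)\ge\max(1,\log(1/b_0))$. By \eqref{H2}, $\int_Ie_0\le\eta L+K$.

\emph{Step 1: removing the rough incoming wave.} Apply Lemma \ref{lem-string} with $\sigma=1/\bar m$, and set $y=\tilde v-(\phi-h)(b)$. By \eqref{crude}, if $\epsilon_0$ is small in terms of $\delta$, then
\begin{equation}\label{vy}
|v-y|\le2\delta\bar m^{-1/2}\le2\delta\rho^{1/2}\qquad\text{on }\Omega_\rho.
\end{equation}
Writing $m_y=\int_\rho^br^{-5}y^6dr$, and using $\tilde v(b,b)=v_0(b)$, we deduce
\begin{equation}\label{comp}
\begin{gathered}
|m-m_y|\le C\delta\bar m,\qquad \rho^{-4}y(b,\rho)^6\le(1+C\delta)e+C\delta/\rho,\\
b^{-4}y(b,b)^6\le Ce_0+C\delta/\rho.
\end{gathered}
\end{equation}
By \eqref{ray}, $y$ is Lipschitz along outgoing rays in $\Omega_\rho$, with
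\[
p:=\partial_+y=2h'(b)-\int_r^bF\,dr'.
\]
Put $p_0=p(b,\rho(b))$ and $\cD=p_0^2+\bar m+e$. For a smooth weight $\zeta(r)$, the change of variable $a=b-2r$ shows that $\int_\rho^b\zeta y^6dr$ is Lipschitz in $b$, with
\begin{equation}\label{flux}
2\frac d{db}\int_\rho^b\zeta y^6dr=\int_\rho^b(\zeta'y^6+6\zeta y^5p)\,dr+\zeta y^6\big|_{r=b}+(1-2\rho')\zeta y^6\big|_{r=\rho}.
\end{equation}

\emph{Step 2: the inward energy.} Take $\zeta=r^{-4}$. Since $\partial_rp=F$, we have
\[
6\int_\rho^br^{-4}v^5p\,dr=12|h'|^2-3p_0^2.
\]
We need to estimate the error made in replacing $y^5$ by $v^5$. Let $q=\max(|v|,|y|)$ and $R_j=2^j\rho$. Let $m_j$ be the integral of $r^{-5}q^6$ over $[R_j,2R_j]\cap[\rho,b]$, so that $\sum_{j\ge0}m_j\le C\bar m$. By H\"older's inequality, the integrals of $r^{-4}q^4$ and $r^{-4}q^5$ over this interval are at most $CR_j^{-1/3}m_j^{2/3}$ and $CR_j^{1/3}m_j^{5/6}$, respectively. Thus, on the same interval,
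\begin{equation}\label{pbound}
|p|\le|p_0|+C\sum_{i\le j}R_i^{1/3}m_i^{5/6}\le|p_0|+Cr^{1/3}\bar m^{5/6}.
\end{equation}
It follows that
\begin{align*}
\int_\rho^br^{-4}q^4|p|\,dr&\le C\rho^{-1/3}\bar m^{2/3}|p_0|+C\sum_{i\le j}2^{-(j-i)/3}m_j^{2/3}m_i^{5/6}\\
&\le C(\bar m|p_0|+\bar m^{3/2}).
\end{align*}
By \eqref{vy}, we get $\int_\rho^br^{-4}|y^5-v^5||p|\,dr\le C\delta\cD$. Now integrate \eqref{flux} over $I$. The quantity $\int_\rho^b\zeta y^6dr$ is nonnegative and vanishes at $b_0$. Using \eqref{comp}, we obtain
\begin{equation}\label{step2}
4M+3\int_Ip_0^2\le12\int_I|h'|^2+1.02\,S+C\delta\int_I\cD+C(\eta L+K).
\end{equation}

\emph{Step 3: the energy of $h$.} The function $\tilde m=m_y+1/\rho$ is Lipschitz and lies between $\bar m/2$ and $2\bar m$. By H\"older's inequality and \eqref{pbound},
\[
\int_\rho^br^{-5}|y|^5|p|\,dr\le C\bar m^{5/6}\big(\rho^{-2/3}|p_0|+\rho^{-1/3}\bar m^{5/6}\big)\le C\bar m\cD.
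\]
Hence \eqref{flux} with $\zeta=r^{-5}$, together with \eqref{comp}, gives the one-sided bound
\[
(\log\tilde m)'\le C(\cD+e_0).
\]
As $\tilde m\ge1$ and $\tilde m(b_0)=1/b_0$, the total variation of $\log\tilde m$ on $I$ is at most $L+C\int_I(\cD+e_0)$. We may therefore take $\tilde\sigma=1/(2\tilde m)$ in Lemma \ref{lem-string}, and find
\[
\int_0^1|h'|^2\le C\eta\Big(L+\int_I\cD\Big)+CK.
\]
Insert this in \eqref{step2}, and note that $\int_I\cD\le\int_Ip_0^2+M+L+S$. For small $\delta$ this gives \eqref{main}.
\end{proof}

\subsection{The difference of two solutions}

Let $\Delta_\epsilon=\Delta\cap\{r\ge\epsilon\}$ and $d\nu=r^{-2}db\,dr$. For a bounded measurable $W\ge0$ on $\Delta_\epsilon$, define
\[
\cI g(P)=\int_{D(P)\cap\Delta_\epsilon}Wg\,d\nu,\qquad \cI^*g(P)=\int_{\{P'\in\Delta_\epsilon:\,P\in D(P')\}}Wg\,d\nu.
\]
These operators are adjoint with respect to $W\,d\nu$.

\begin{lemma}\label{lem-lin}
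There is an absolute $\omega_0>0$ with the following property. Suppose that the measure $d\fm=W^{3/2}d\nu$ on $\Delta_\epsilon$ satisfies $\fm(\Omega_\rho)\le\omega_0L(\rho)+K$ for all $\rho\in\mathcal R_\epsilon$. Then
\[
\sum_{n\ge0}\cI^n(r^{1/7})+\sum_{n\ge0}(\cI^*)^n(r^{1/7})\le Ce^{CK}r^{1/8}\qquad\text{on }\Delta_\epsilon.
\]
\end{lemma}

\begin{proof}
For $P\in\Delta_\epsilon$ let $\rho_P=1/(100k_P)\in\mathcal R_\epsilon$. With $\tau$ small and $\Lambda$ large, both absolute, set $\omega_0=\tau/\Lambda$ and
\[
\Psi(P)=\sup\big\{\Lambda\fm(\Omega_\rho\cap\{b'\le b\})-\tau L(\rho):\ \rho\in\mathcal R_\epsilon,\ \rho\le\rho_P\big\}.
\]
By \eqref{geo} and the hypothesis, $-200\tau\log(2/r)\le\Psi\le\Lambda K$. For small $\tau$, the weight $\varphi=r^{1/8}e^{2\Psi/3}$ therefore satisfies $cr^{1/7}\le\varphi\le e^{\Lambda K}r^{1/8}$. It is enough to show that $\cI g\le\varphi/2$ for every measurable $0\le g\le\varphi$.

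Fix $P$. For $k\in\mathbb Z$ let $D_k$ be the part of $D(P)\cap\Delta_\epsilon$ where $2^kr\le r'<2^{k+1}r$. We use four facts:
\begin{itemize}
\item $b'\le b$ on $D_k$;
\item $|b-b'|\le2\max(r,r')$ on $D_k$;
\item $b'$ varies by at most $2^{k+2}r$ on $D_k$;
\item $\nu(D_k)\le2\min(1,2^{-k})$.
\end{itemize}
Let $P'\in D_k$, and let $\rho$ be a competitor in the definition of $\Psi(P')$. By the third fact, $D_k\subset\Omega_{\rho_{P'}}\subset\Omega_\rho$. The function $\min(\rho,\rho_P)$ is a competitor for $\Psi(P)$. By the second fact and \eqref{geo},
\[
L(\min(\rho,\rho_P))\le L(\rho)+100\int_0^1|k_P-k_{P'}|\le L(\rho)+C(1+|k|).
\]
Using the first fact, we conclude that
\[
\Psi(P')\le\Psi(P)-\Lambda\fm(D_k\cap\{b''>b'\})+C\tau(1+|k|).
\]
The $b$-marginal of $\fm$ has no atoms, so
\[
\int_{D_k}e^{-\Lambda\fm(D_k\cap\{b''>b'\})}d\fm(P')\le\frac1\Lambda.
\]
H\"older's inequality now gives
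\begin{align*}
\cI g(P)&\le\sum_k\nu(D_k)^{1/3}\Big(\int_{D_k}g^{3/2}d\fm\Big)^{2/3}\\
&\le C\Lambda^{-2/3}\varphi(P)\sum_k\min(1,2^{-k/3})\,2^{k/8}e^{C\tau(1+|k|)}.
\end{align*}
The series converges for small $\tau$, and we then choose $\Lambda$ large.

For fixed $r'$, the section of the domain of integration of $\cI^*$ lies in $[b,b+2r']$ and has length at most $2\min(r,r')$. So the same four facts hold with the order of $b$ reversed, and the same proof applies.
\end{proof}

Let $f,f_*$ be $\kappa$-solutions with admissible data $\phi,\phi_*$, both satisfying the hypotheses of Proposition \ref{prop-mor}. Let $K=K(\phi)+K(\phi_*)$, and put
\[
W=5r^{-2}(v^4+v_*^4)+\omega.
\]
Then $\fm(\Omega_\rho)\le C\omega L(\rho)+CK$. We now fix $\omega$ so small that Lemma \ref{lem-lin} applies. \emph{This fixes $\eta$ for the rest of the paper.}

Suppose that $|v|,|v_*|\le Ar^\gamma$, with $\frac9{20}\le\gamma<\frac12$. By \eqref{dal}, on $\Delta_\epsilon$,
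\[
|v-v_*|\le q+C(\kappa+A^5\epsilon^{5\gamma-2})+\cI|v-v_*|,
\]
where $q=|(\phi-\phi_*)(b)-(\phi-\phi_*)(a)|$, and the term $A^5\epsilon^{5\gamma-2}$ accounts for the region $r'<\epsilon$. Lemma \ref{lem-lin} allows us to iterate this inequality, which gives
\begin{equation}\label{diff}
|v-v_*|\le\sum_{n\ge0}\cI^nq+Ce^{CK}\epsilon^{-1/7}(\kappa+A^5\epsilon^{5\gamma-2})\qquad\text{on }\Delta_\epsilon.
\end{equation}
We draw two consequences. The first is a stability estimate.

\begin{proposition}\label{prop-stab}
Let $c_0=10^{-4}$ and $0<T'<T_0\le1$. Let $f$ be a solution on $[0,T_0]$ with admissible datum $\phi$. For all sufficiently small $\kappa>0$, every $\kappa$-solution $f_*$ on $[0,T_0]$ with datum $\phi$ and $|v_*|\le\kappa^{-c_0}r^{9/20}$ satisfies
\[
\sup_{0\le t\le T'}\|f(t)-f_*(t)\|_\infty\le\kappa^{c_0}.
\]
\end{proposition}

\begin{proof}
Here constants may depend on $f$ and $T_0-T'$. Apply \eqref{diff} with $q=0$, $\epsilon=\kappa^{1/3}$, $A=\kappa^{-c_0}$ and $\gamma=9/20$. For $r<\epsilon$ use the bound $|v-v_*|\le2A\epsilon^{9/20}$. This gives $|v-v_*|\le C\kappa^{1/30}$ on $\Delta$. Consequently, for $t\le T'$ and $r<T_0-T'$,
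\[
|F-F_*|\le Cr^{-4}(Ar^{9/20})^{24/5}|v-v_*|^{1/5}\le C\kappa^{1/200}r^{-46/25}.
\]
Since $46/25<2$, this region contributes at most $C\kappa^{1/200}$ to the difference of the Duhamel integrals. For $r\ge T_0-T'$ we have $|F-F_*|\le C\|f-f_*\|_\infty$, as long as $\|f-f_*\|_\infty\le1$. Gronwall's inequality and a continuity argument yield $\|f-f_*\|_\infty\le C\kappa^{1/200}$ on $[0,T']$.
\end{proof}

The second consequence is that a change of the datum near the origin is forgotten at most times, even at the scale of the change.

\begin{proposition}\label{prop-forget}
There is an absolute $c_1>0$ with the following property. Let $0<\ell\le\frac12$. Let $f,f_*$ be solutions on $[0,1]$, bounded by $\ell^{-c_1}$ in $C^{1/2-c_1}(\mathbb T)$. Suppose that their data are admissible and agree outside $[-\ell,\ell]$. Then
\[
\Theta(t)=\min\Big(1,\sup_{\ell/2\le r\le1/2}r^{-1/2}|v-v_*|(t,r)\Big)
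\]
satisfies $\int_0^{1/2}\Theta\,dt\le Ce^{C(K(\phi)+K(\phi_*))}\ell^{1/200}$.
\end{proposition}

\begin{proof}
We may assume $\ell$ small. Use \eqref{diff} with $T_0=1$, $\kappa=0$, $\epsilon=\ell^{3/2}$, $\gamma=\frac12-c_1$ and $A=2\ell^{-c_1}$. Its last term is at most $Ce^{CK}\ell^{15/28-Cc_1}$.

The function $q$ is supported in $|a|\le\ell$ and bounded by $C\ell^{1/2-2c_1}$. Also $\omega\le W\le C\ell^{-Cc_1}$ on $\Delta_\epsilon$. By duality and Lemma \ref{lem-lin},
\begin{align*}
\omega\int_{\Delta_\epsilon}\Big(\sum_n\cI^nq\Big)r^{1/7}d\nu&\le Ce^{CK}\int_{\Delta_\epsilon}Wq\,r^{1/8}d\nu\\
&\le Ce^{CK}\ell^{3/2-Cc_1}\epsilon^{-7/8}=Ce^{CK}\ell^{3/16-Cc_1}.
\end{align*}
Since $r^{-3/2}\le r^{1/7-2}$, the two estimates together give
\[
\int_0^{1/2}\int_{\ell/2}^{1/2}|v-v_*|\,r^{-3/2}\,dr\,dt\le Ce^{CK}\ell^{1/28-Cc_1}.
\]
Fix $t$, and let $r$ attain the supremum in $\Theta(t)$. By the H\"older bound, $|v-v_*|\ge\Theta r^{1/2}/2$ on an adjacent subinterval of $[\ell/2,1/2]$ of length $c\Theta^3\ell^{Cc_1}r$. Hence the inner integral is at least $c\Theta^4\ell^{Cc_1}$. H\"older's inequality in $t$ concludes the proof, for $c_1$ small.
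\end{proof}

\section{Proof of Theorem \ref{thm1}: the Gibbs measure and stationary solutions}

In this section $\theta>0$ is arbitrary, and constants may depend on it. We use Harg\'e's inequality \cite{Ha} in the following form. If $U:X\to[0,\infty)$ is continuous, convex and even, and $\Xi:X\to[0,\infty]$ is convex and lower semicontinuous, then
\begin{equation}\label{dom}
\frac{\int\Xi\,e^{-U}d\mu_F}{\int e^{-U}d\mu_F}\le\int\Xi\,d\mu_F.
\end{equation}
To pass from $\R^n$ to $X$, approximate $\Xi$ from below by convex Lipschitz functions and replace $\phi$ by $P_M\phi$. The bound \eqref{dom} persists under weak limits of the measures on the left. Combined with the standard Gaussian estimates, it gives
\begin{equation}\label{hold}
\|\phi\|_{L^q(\mu_N;C^\gamma)}+\|P_N\phi\|_{L^q(\mu_N;C^\gamma)}\le C_\gamma\sqrt q\qquad(0<\gamma<\tfrac12,\ q\ge2).
\end{equation}
In particular $(\mu_N)$ is tight.

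Under $\mu_F$, $v_0$ is a Brownian bridge of variance $\theta$, independent of $v_1$. Its sine series gives
\begin{equation}\label{var}
\E|P_Nv_0(r)|^2\le C\min(r,Nr^2),\qquad\E|(1-P_N)v_0(r)|^2\le C\min(r,N^{-1}).
\end{equation}

\subsection{The limiting measure}

For $0<r_0\le\frac12$, let $\cF(r_0)$ be the $\sigma$-algebra generated by $v_0|_{[r_0,1]}$ and $v_1$, and put
\[
V^{r_0}=\frac1{6\theta}\int_{r_0}^1r^{-4}v_0^6\,dr.
\]
Let $w(s)=e^{s/2}v_0(e^{-s})$, so that $r^{-4}v_0^6\,dr$ becomes $w^6ds$. Under $\mu_F$, given $\cF(r_0)$, the process $w$ continues for $s\ge\log(1/r_0)$ as an Ornstein--Uhlenbeck process, reversible for $\mathfrak g=N(0,\theta)$. The law of each $w(s)$, $s\ge\log2$, has density at most $\sqrt2$ with respect to $\mathfrak g$. By the ergodic theorem,
\begin{equation}\label{erg}
V^{r_0}/\log(1/r_0)\to\tfrac52\theta^2\qquad\mu_F\text{-almost surely as }r_0\to0.
\end{equation}

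The associated Feynman--Kac operator on $L^2(\mathfrak g)$ is
\[
\mathcal H=-\frac\theta2\partial_w^2+\frac w2\partial_w+\frac{w^6}{6\theta}.
\]
It is conjugate to a Schr\"odinger operator with confining potential. So it has discrete spectrum and a simple lowest eigenvalue $E$, with a smooth normalized eigenfunction $\psi>0$. Testing with the constant function, which is not an eigenfunction, gives $0<E<\frac52\theta^2$.

We also record that
\begin{equation}\label{ric}
|\psi'(w)/\psi(w)|\le C(1+|w|^3).
\end{equation}
Indeed, $z=-\psi'/\psi$ satisfies $z'\ge\frac12z^2-C(1+w^6)$. If $|z|$ exceeded a large multiple of $1+|w|^3$ at some point, then $z$ would blow up within distance one of that point.

\begin{lemma}\label{lem-meas}
The measures $\mu_N$ converge weakly to a measure $\mu_G\perp\mu_F$. For some $c_\theta>0$ and all $0<r_0\le\frac12$,
\begin{equation}\label{dens}
\frac{d\mu_G}{d\mu_F}\Big|_{\cF(r_0)}=c_\theta\,r_0^{-E}\,\psi\big(r_0^{-1/2}v_0(r_0)\big)\,e^{-V^{r_0}}.
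\end{equation}
\end{lemma}

\begin{proof}
The right side of \eqref{dens} is a $\mu_F$-martingale as $r_0$ decreases. Choose $c_\theta$ so that its mean is one.

Fix $\epsilon<r_0$. Write $v_0=v^{\rm in}+v^{\rm out}$, where $v^{\rm in}$ equals $v_0$ on $[0,\epsilon]$, is affine on $[\epsilon,1]$, and vanishes at $1$. The two parts are independent under $\mu_F$. Let $\tilde\mu_N$ be the probability measure proportional to $e^{-U_N}\mu_F$, where
\[
U_N=\frac1{6\theta}\int_0^\epsilon r^{-4}(P_Nv^{\rm in})^6\,dr+V^\epsilon.
\]
We claim that $\mu_N-\tilde\mu_N\to0$ in total variation.

For $r\le\epsilon$ we have $P_Nv^{\rm out}(r)=-(1-P_N)v^{\rm out}(r)$, whose variance is at most $C/N$ by independence and \eqref{var}. For $r\le\epsilon/2$ and $k\in H^1_0(\epsilon,1)$, the bound for the Dirichlet kernel away from the diagonal gives $|(P_Nk)'(r)|\le C\epsilon^{-1}\|k'\|_2$. As $H^1_0(\epsilon,1)$ is the Cameron--Martin space of $v^{\rm out}$, the variance of $P_Nv^{\rm out}(r)$ is also at most $C_\epsilon r^2$. Hence, by \eqref{dom}, \eqref{var} and H\"older's inequality,
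\[
\E\,|V(P_N\phi)-U_N|\le C_\epsilon\int_0^1r^{-3/2}\min(r,N^{-1/2})\,dr\to0
\]
under both $\mu_N$ and $\tilde\mu_N$. The sum of the two relative entropies between these measures is the difference of the two means of $V(P_N\phi)-U_N$. The claim thus follows from Pinsker's inequality.

Now condition $\tilde\mu_N$ on $v_0|_{[0,\epsilon]}$, and let $\xi=\epsilon^{-1/2}v_0(\epsilon)$. By the Markov property, the conditional measure on $\cF(r_0)$ has density with respect to $\mu_F$ proportional to
\[
e^{-V^{r_0}}\,p_s\big(\xi,r_0^{-1/2}v_0(r_0)\big),\qquad s=\log(r_0/\epsilon),
\]
where $p_s$ is the symmetric kernel of $e^{-s\mathcal H}$ relative to $\mathfrak g$. By the spectral gap, $e^{Es}p_s(\xi,\cdot)\to\psi(\xi)\psi$ in $L^2(\mathfrak g)$, locally uniformly in $\xi$. By \eqref{dom}, $\E_{\tilde\mu_N}\xi^2\le\theta$. Letting $N\to\infty$ and then $\epsilon\to0$, we see that every weak limit of $(\mu_N)$ satisfies \eqref{dens}. This determines the limit.

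Finally, \eqref{erg} and $E<\frac52\theta^2$ show that the martingale \eqref{dens} tends to zero in $\mu_F$-probability. Hence $\mu_G\perp\mu_F$.
\end{proof}

\subsection{Bounds for the truncated evolution}

\begin{lemma}\label{lem-apriori}
Let $0<\gamma<\frac12$ and $T<\infty$. There is $\vartheta>0$ such that, uniformly in $N$,
\begin{equation}\label{mom}
\big\|\,\|f_N\|_{C^\vartheta([-T,T];C^\gamma)}\big\|_{L^q(\mu_N)}\le Cq^{5/2}\qquad(q\ge2).
\end{equation}
Moreover, almost surely for each of $\mu_F$ and $\mu_G$,
\begin{equation}\label{as}
\sup_{|t|\le T}\|f_N(t)\|_{C^\gamma}=N^{o(1)}\quad\text{or smaller, as }N\to\infty.
\end{equation}
\end{lemma}

\begin{proof}
By invariance, \eqref{hold} holds for $f_N(t)$ at every time. The equation gives
\[
\|\partial_tf_N\|_{H^{-1}}\le C(\|f_N\|_2+\|G\|_1)\le C(1+\|f_N\|_{C^{9/20}})^5.
\]
Interpolate between $H^{-1}$ and $C^{\gamma'}$, where $\gamma<\gamma'<\frac12$. For some $\vartheta>0$ we obtain
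\[
\|f_N(t)-f_N(t')\|_{L^q(\mu_N;C^\gamma)}\le Cq^{5/2}|t-t'|^{2\vartheta}.
\]
Kolmogorov's chaining argument gives \eqref{mom}.

Fix $\varepsilon>0$, and let $\mathcal A_N$ be the event that the left side of \eqref{as} exceeds $N^\varepsilon$. It depends only on $P_N\phi$, and \eqref{mom} gives $\mu_N(\mathcal A_N)\le C\exp(-cN^{2\varepsilon/5})$. By \eqref{var}, the $q$th moment of $V(P_N\phi)$ under $\mu_F$ is $O((\log N)^q)$. Thus, for every $q$,
\[
\mu_F(\mathcal A_N)\le e^{N^{\varepsilon/5}}\mu_N(\mathcal A_N)+\mu_F\big(V(P_N\phi)>N^{\varepsilon/5}\big)=O(N^{-q}).
\]
By the Borel--Cantelli lemma, it remains to show that the law of $P_N\phi$ under $\mu_G$ is at most $CN^C$ times its law under $\mu_F$.

Let $M>N$, $\phi_1=P_N\phi$ and $\phi_2=(P_M-P_N)\phi$. The density of $\phi_1$ under $\mu_M$, relative to $\mu_F$, is $Z_M^{-1}\E_{\phi_2}e^{-V(\phi_1+\phi_2)}$. It is even. It is also log-concave, since marginals of log-concave functions are log-concave \cite{Pr}. So its maximum is $Z'/Z_M$, where $Z'=\int e^{-V(\phi_2)}d\mu_F$. Let $\E'$ denote expectation for $e^{-V(\phi_2)}\mu_F/Z'$. Jensen's inequality, \eqref{dom} and \eqref{var} give
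\begin{align*}
\log(Z'/Z_M)&\le\E'\big[V(\phi_1+\phi_2)-V(\phi_2)\big]\\
&\le C\int_0^1r^{-3/2}\min(r^{1/2},N^{1/2}r)\,dr\le C\log(2N).
\end{align*}
Now let $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If $|v|\le Ar^{9/20}$, then
\[
|G(\tau,x)-G(\tau,x')|\le CA^5\big||x|^{-3/4}-|x'|^{-3/4}\big|\qquad(|x|,|x'|\le1).
\]
So, for $|t|\le T$, the integral in \eqref{duh} has $C^{1/4}$ norm at most $C_TA^5$. Since $P_N$ commutes with translations and has norm $O(\log N)$ on $X$,
\begin{equation}\label{err}
\Big\|(1-P_N)\int_0^tG(\tau,\cdot+t-\tau)\,d\tau\Big\|_\infty\le C_TA^5N^{-1/5}.
\end{equation}
By \eqref{mom}, the laws of the stationary processes $f_N$ under $\mu_N$ are tight in $C([-T,T];C^{9/20})$ for every $T$. Let $\PP$ be a subsequential limit. It is stationary, and its marginal is $\mu_G$ by Lemma \ref{lem-meas} and \eqref{hold}. The Duhamel integral is continuous for this topology, so \eqref{err} shows that $\PP$ is carried by solutions. The bound \eqref{mom} passes to $\PP$ by lower semicontinuity.
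\end{proof}

\section{Proof of Theorem \ref{thm2}: uniqueness and convergence}

We now assume that $\theta$ is small. Constants $C,c$ without subscripts are again absolute.

\subsection{Random data are admissible}

\begin{lemma}\label{lem-adm}
For small $\theta$, we have $\int e^{cK(\phi)/\theta}d\mu_G<\infty$, and $K(\phi)<\infty$ holds $\mu_F$-almost surely.
\end{lemma}

\begin{proof}
Under $\mu_F$, the Haar coefficients $\xi_J$ of $\phi'$ on $[0,1]$ are independent $N(0,\theta/2)$ variables. The Schauder expansion of $\phi-\phi_J$ gives
\[
\beta_J\le\sum_{k\ge0}2^{-k/2}\max\big\{|\xi_{J'}|:J'\subset J,\ |J'|=2^{-k}|J|\big\}.
\]
Therefore the seminorm $Y_\cT=(\sum_{J\in\cT}\beta_J^2)^{1/2}$ satisfies $Y_\cT\le C\|\xi\|_{\ell^2}$ and $\E Y_\cT^2\le C\theta|\cT|$. Gaussian concentration yields $\E e^{cY_\cT^2/\theta}\le Ce^{C|\cT|}$. There are at most $4^n$ trees with $n$ members. So, when $\theta$ is small compared with $\eta$,
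\[
\E\sum_\cT\exp\big(c(Y_\cT^2-\eta|\cT|)/\theta\big)<\infty.
\]
By \eqref{dom} the same holds under $\mu_G$. This treats \eqref{H1}, and $|\phi(1)-\phi(0)|^2$ is treated in the same way.

Under $\mu_F$, condition \eqref{H2} follows from \eqref{erg}. Under $\mu_G$, formula \eqref{dens} gives $\E e^{V^{r_0}}\le C_\theta r_0^{-E}$. Hence
\[
e^Y:=1+\sum_{j\ge1}2^{-(E+1)j}\exp(V^{2^{-j}})
\]
is integrable, and
\[
\int_{r_0}^1r^{-4}v_0^6\,dr\le6\theta\big((E+1)\log(2/r_0)+Y\big).
\]
For small $\theta$ this is \eqref{H2}, with the required exponential moment.
\end{proof}

\subsection{Data distributed according to $\mu_G$}

Time reversal acts on profiles by $\check\phi(x)=-\phi(-x)$. It fixes $v_0$, changes the sign of $v_1$, and preserves $\mu_F$ and $\mu_G$.

Call a global solution $f$ \emph{regular} if it is locally bounded in $C^\gamma$ for all $\gamma<\frac12$, and both $f(t)$ and its reversal are admissible for almost every $t$. This property is invariant under time translations. By Lemma \ref{lem-adm} and Fubini's theorem, $\PP$-almost every $f$ is regular.

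\begin{lemma}\label{lem-conv}
Let $f$ be regular and $\phi=f(0)$. Suppose that $\phi$ and $\check\phi$ are admissible, and that \eqref{as} holds for all $\gamma<\frac12$ and $T<\infty$. Then $\phi$ satisfies (i) and (ii) of Theorem \ref{thm2}.
\end{lemma}

\begin{proof}
By symmetry we consider positive times. Choose $0=t_0<t_1<\cdots$ with $\frac14\le t_{j+1}-t_j\le\frac12$ and each $f(t_j)$ admissible.

Any other solution is a $\kappa$-solution for every $\kappa>0$. Applying Proposition \ref{prop-stab} successively at the times $t_j$, and letting $\kappa\to0$, proves (i).

For (ii), suppose that $\|f_N(t_j)-f(t_j)\|_\infty\le N^{-d}$ for large $N$, where $0<d\le\frac15$. This holds for $j=0$, since $\phi\in C^{9/20}$. By \eqref{err} and \eqref{as}, for large $N$ the function $f_N(t_j+\cdot)$ is a $\kappa$-solution on $[0,1]$ with datum $f(t_j)$ and $\kappa=N^{-d/2}$. By \eqref{as}, it also satisfies the amplitude hypothesis of Proposition \ref{prop-stab}. Thus
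\[
\|f_N-f\|_\infty\le N^{-c_0d/2}\qquad\text{on }[t_j,t_{j+1}].
\]
By induction, $f_N\to f$ uniformly on $[0,T]\times\mathbb T$ at a polynomial rate. Interpolating with \eqref{as} gives convergence in $C([0,T];C^\gamma)$ for every $\gamma<\frac12$. This implies (ii).
\end{proof}

Lemmas \ref{lem-apriori}, \ref{lem-adm} and \ref{lem-conv} prove (i) and (ii) for $\mu_G$-almost every $\phi$. The map $\Phi_t$ is measurable, being an almost sure limit of the truncated flows, and $f(t)=\Phi_tf(0)$ holds $\PP$-almost surely. The invariance of $\mu_G$ and the group property now follow from the stationarity of $\PP$. By uniqueness, $\PP$ is also invariant under time reversal.

\subsection{Data distributed according to $\mu_F$}

It remains to show that $\mu_F$-almost every $\phi$ lies on a regular solution. Let $\mu_F'$ be the probability measure proportional to $\exp(-V^{1/2})\mu_F$, which is equivalent to $\mu_F$. Write $\cF_k=\cF(2^{-k})$. By \eqref{dens}, the density of $\mu_F'$ with respect to $\mu_G$ on $\cF_k$ is
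\[
\Gamma_k=\frac{c_\theta'\,2^{-Ek}}{\psi(2^{k/2}v_0(2^{-k}))}\exp\Big(\frac1{6\theta}\int_{2^{-k}}^{1/2}r^{-4}v_0^6\,dr\Big).
\]
To truncate it, fix $R\ge1$ and introduce the seminorms
\[
\mathcal N_k=\max_{1\le j\le k}\max\bigg\{\Big(\frac1{R+16\theta^3j}\int_{2^{-j}}^{1/2}r^{-4}v_0^6\,dr\Big)^{1/6},\ \frac{2^{j/2}|v_0(2^{-j})|}{Rj^{1/8}}\bigg\}.
\]
Put $\chi_k=\min(1,(2-\mathcal N_k)_+)$ and $H_k=\chi_k\Gamma_k$. The $\chi_k$ decrease to a limit $\chi$. By \eqref{erg} and the Gaussian tail bound, $\mu_F(\chi=1)\to1$ as $R\to\infty$. Since $\Gamma_k$ is a $\mu_G$-martingale,
\begin{equation}\label{super}
\E_{\mu_G}[H_{k+1}\mid\cF_k]\le H_k.
\end{equation}

Where $\mathcal N_k\le2$, the exponential in $\Gamma_k$ is at most $C_{R,\theta}2^{C\theta^2k}$. There, by \eqref{ric}, the factor $1/\psi$ is at most $\exp(C_{R,\theta}k^{1/2})$. Differentiating along line segments, and using \eqref{ric} again, we obtain
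\begin{equation}\label{lip}
\begin{gathered}
0\le H_k\le C_{R,\theta}2^{C\theta^2k},\\
|H_k(\phi)-H_k(\phi_*)|\le C_{R,\theta}2^{C\theta^2k}\sup_{2^{-k}\le r\le1/2}r^{-1/2}|v_0-v_{0*}|.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem-l2}
For small $\theta$ and every $R$, the functions $f\mapsto\int_0^{1/2}H_k(f(-t))\,dt$ are bounded in $L^2(\PP)$, uniformly in $k$.
\end{lemma}

\begin{proof}
Set
\[
\mathcal C(j,l)=\int_0^{1/2}\E_{\mu_G}\big[H_j(\phi)H_l(\Phi_t\phi)\big]\,dt.
\]
By stationarity and time reversal, $\mathcal C$ is symmetric, and the square of the norm in question is at most $\mathcal C(k,k)$.

Let $\phi$ have law $\mu_G$, and let $\phi_*$ be a conditionally independent copy of $\phi$ given $\cF_k$. Then $\phi_*$ also has law $\mu_G$, and $\phi=\phi_*$ outside $[-\ell,\ell]$, where $\ell=2^{-k}$. By \eqref{super},
\[
\E\big[H_{k+1}(\phi)H_l(\Phi_t\phi_*)\big]\le\E\big[H_k(\phi_*)H_l(\Phi_t\phi_*)\big].
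\]
Hence, for $l\in\{k,k+1\}$, \eqref{lip} gives
\[
\mathcal C(k+1,l)\le\mathcal C(k,l)+C_{R,\theta}2^{C\theta^2k}\,\E\int_0^{1/2}\Theta\,dt,
\]
where $\Theta$ is the function of Proposition \ref{prop-forget} for the solutions $\Phi_t\phi$ and $\Phi_t\phi_*$. By \eqref{mom} for $\PP$, the H\"older hypothesis of that proposition fails with probability at most $C_\theta\ell$. By Lemma \ref{lem-adm}, $\E e^{C(K(\phi)+K(\phi_*))}<\infty$ for small $\theta$. So the last expectation is at most $C_\theta2^{-k/200}$. Using the inequality twice, together with the symmetry of $\mathcal C$, we find
\[
\mathcal C(k+1,k+1)\le\mathcal C(k,k)+C_{R,\theta}2^{(C\theta^2-1/200)k}.
\]
The errors are summable when $\theta$ is small.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm2}]
On $[0,\frac12]\times C(\R;X)$ consider the measures
\[
dQ_k=H_k(f(-t))\,dt\,d\PP(f).
\]
By Lemma \ref{lem-l2} they are tight, and the $f$-marginal of a subsequential limit $Q$ is absolutely continuous with respect to $\PP$. In particular, $Q$-almost every $f$ is a regular solution.

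Under $Q_k$, the pair $(t,f(-t))$ has distribution $dt\otimes H_k\mu_G$. On $\cF_j$, with $j\le k$, the measure $H_k\mu_G$ agrees with $\chi_k\mu_F'$. The map $(t,f)\mapsto(t,f(-t))$ is continuous, so under $Q$ this pair has distribution $dt\otimes\chi\mu_F'$. Thus $\chi\mu_F'$-almost every $\phi$ lies on a regular solution. (The set of such $\phi$ is analytic, hence measurable.) Letting $R\to\infty$, the same is true of $\mu_F$-almost every $\phi$. Lemmas \ref{lem-apriori}, \ref{lem-adm} and \ref{lem-conv} now give (i) and (ii) for $\mu_F$.

By uniqueness, $f(0)=\Phi_tf(-t)$ holds $Q$-almost everywhere. So $\int_0^{1/2}(\Phi_t)_*(\chi\mu_F')\,dt$ is the distribution of $f(0)$ under $Q$, which is absolutely continuous with respect to $\mu_G$. Letting $R\to\infty$ proves the last assertion.
\end{proof}

We end by showing that the convergence statement for free data cannot hold for all powers.

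\begin{proposition}\label{prop-fail}
Let $\alpha>6$, $\theta>0$, $T>0$ and $2-\frac\alpha4<s<\frac12$. Then, $\mu_F$-almost surely, the sequence $(u_N,\partial_tu_N)$ is unbounded in $C([0,T];H^s\times H^{s-1})$.
\end{proposition}

\begin{proof}
We have $P_Nu_0(0)=\sqrt{2\theta}\sum_{n\le N}g_n$, which almost surely exceeds $\sqrt N$ for infinitely many $N$. As a function of $r\in\R$, $P_Nu_0$ is entire of exponential type $\pi N$, and its modulus attains its supremum on $[0,1]$. By Bernstein's inequality, $|P_Nu_0|$ is at least half this supremum on a subinterval of $[0,1]$ of length $c/N$. For these $N$, the conserved energy $\mathcal E_N$ of \eqref{trunc} therefore satisfies
\[
\mathcal E_N\gtrsim\int_B|P_Nu_0|^{\alpha+2}\gtrsim N^{\frac{\alpha+2}2-3}.
\]
On the other hand,
\[
\frac d{dt}\int_Bu_N\partial_tu_N=\int_B\big(|\partial_tu_N|^2-|\nabla u_N|^2-|u_N|^{\alpha+2}\big)\le2\|\partial_tu_N\|_2^2-2\mathcal E_N.
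\]
Integrating over $[0,T]$ gives
\[
\mathcal E_N\lesssim_T\sup_{[0,T]}\big(\|u_N\|_2^2+\|\partial_tu_N\|_2^2\big)\lesssim N^{2-2s}\sup_{[0,T]}\|(u_N,\partial_tu_N)\|_{H^s\times H^{s-1}}^2.
\]
The last supremum is thus at least a constant times $N^{\alpha/2-4+2s}$ for infinitely many $N$, and this exponent is positive.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} J. Bourgain, Periodic nonlinear Schr\"odinger equation and invariant measures, \emph{Comm. Math. Phys.} 166 (1994), 1--26.

\bibitem{BB} J. Bourgain and A. Bulut, Invariant Gibbs measure evolution for the radial nonlinear wave equation on the 3d ball, \emph{J. Funct. Anal.} 266 (2014); arXiv:1304.1477.

\bibitem{Br} B. Bringmann, Almost-sure scattering for the radial energy-critical nonlinear wave equation in three dimensions, \emph{Anal. PDE} 13 (2020), no.~4.

\bibitem{BDNY} B. Bringmann, Y. Deng, A. Nahmod and H. Yue, Invariant Gibbs measures for the three dimensional cubic nonlinear wave equation, \emph{Invent. Math.} 236 (2024).

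\bibitem{BCST} N. Burq, N. Camps, C. Sun and N. Tzvetkov, Beyond the probabilistic scaling for NLS on the ball, arXiv:2606.07010.

\bibitem{BTT} N. Burq, L. Thomann and N. Tzvetkov, Remarks on the Gibbs measures for nonlinear dispersive equations, \emph{Ann. Fac. Sci. Toulouse Math.} 27 (2018).

\bibitem{BT1} N. Burq and N. Tzvetkov, Random data Cauchy theory for supercritical wave equations II: a global existence result, \emph{Invent. Math.} 173 (2008), 477--496.

\bibitem{BT2} N. Burq and N. Tzvetkov, Probabilistic well-posedness for the cubic wave equation, \emph{J. Eur. Math. Soc.} 16 (2014), 1--30.

\bibitem{Ha} G. Harg\'e, A convex/log-concave correlation inequality for Gaussian measure and an application to abstract Wiener spaces, \emph{Probab. Theory Related Fields} 130 (2004), 415--440.

\bibitem{Ka} J.-P. Kahane, Sur le chaos multiplicatif, \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985), 105--150.

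\bibitem{LS} M. Lifshits and E. Setterqvist, Energy of taut strings accompanying Wiener process, arXiv:1405.1651.

\bibitem{MV} H. McKean and K. Vaninsky, Statistical mechanics of nonlinear wave equations, in \emph{Trends and Perspectives in Applied Mathematics}, Springer, 1994.

\bibitem{Pr} A. Pr\'ekopa, On logarithmic concave measures and functions, \emph{Acta Sci. Math. (Szeged)} 34 (1973), 335--343.

\bibitem{Sh} R. Shen, Energy distribution of radial solutions to energy subcritical wave equation with an application on scattering theory, arXiv:1808.08656.

\bibitem{dS} A.-S. de Suzzoni, Invariant measure for the cubic wave equation on the unit ball of $\R^3$, arXiv:1101.4837.

\bibitem{Xu} S. Xu, Invariant Gibbs measure for 3D NLW in infinite volume, arXiv:1405.3856.

\end{thebibliography}

\end{document}
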